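\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\hs}[1]{\|#1\|_2}

\begin{document}
\title[Upper transport bounds for the Bernoulli-Anderson model]{Upper transport bounds for the Bernoulli-Anderson model in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean square displacement in the Anderson model on $\Z^d$ is at most $Ct^2e^{-c\sqrt{\log t}}$. The bound holds in every dimension, without energy cutoff or time averaging, for every bounded non-constant single-site distribution, including Bernoulli distributions at arbitrary coupling, and in any bounded stationary background. It follows from a bound on the conductance per channel of a disordered slab that is uniform in the cross-section.
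\end{abstract}

\maketitle

\section{Introduction}

We consider the operators
\begin{equation}\label{model}
(H\psi)(x)=-\sum_{|y-x|=1}\psi(y)+(U(x)+\omega_x)\psi(x)
\end{equation}
on $\ell^2(\Z^d)$. The $\omega_x$ are independent, identically distributed, bounded and not almost surely constant. The background $U$ is a bounded stationary random field independent of $\omega$. The case we have most in mind is the Bernoulli-Anderson model, where $U=0$ and $\omega_x$ takes two values.

The spreading of a wave packet is measured by the moments of the position operator $X$ and their Abelian means,
\begin{equation}\label{moments}
m(t,p)=\big\||X|^{p/2}e^{-itH}\delta_0\big\|^2,\qquad
M(T,p)=\frac2T\int_0^\infty e^{-2t/T}m(t,p)\,dt .
\end{equation}
For any bounded potential one has the ballistic bound
\begin{equation}\label{ballistic}
m(t,p)\le C_p(1+t)^p ,
\end{equation}
and periodic potentials attain this rate. We ask how much independent disorder improves on \eqref{ballistic} when nothing is known about localization.

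Damanik, Lenz and Stolz \cite{DLS} proved super-diffusive lower bounds for one-dimensional Bernoulli-Anderson models with critical energies. They singled out dynamical upper bounds for random operators that are not dynamically localized as an open problem. In one dimension such bounds can be obtained from transfer matrices \cite{DT}. Jitomirskaya and Schulz-Baldes \cite{JS} showed in this way that the lower bounds of \cite{JSS} for random polymers are sharp, and Nakano and Xia \cite{NX} determined the exponents of random mosaic operators. Here we address the problem in arbitrary dimension. We will show that
\begin{equation}\label{headline}
\E\, m(t,2)\le C\,t^2\exp\big(-c\sqrt{\log t}\,\big).
\end{equation}
The gain over ballistic motion exceeds every power of $\log t$. It is not a power of $t$, and so it falls short of the diffusive bound that is expected to hold.

The proof counts the open transmission channels of a slab. The reflection matrix of the slab is bounded. Its conditional expectations, given more and more layers, therefore form a martingale whose increments are mostly very small. On the other hand, changing the potential at one site scatters an open channel backwards. The difficulty is that the far part of the sample could cancel this backscattering, and a two-valued potential offers no spectral averaging with which to prevent this. We use a Szeg\H o factorization to carry the smallness of the martingale increment to a complex energy. There the far part is invisible, and a lower bound on the variance gives a contradiction. The factorization loses little unless a fixed fraction of the channels closes between two length scales. Hence such a fraction must close.

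Let us place \eqref{headline} among earlier results. Simon \cite{S} proved that pure point spectrum excludes ballistic motion. For Bernoulli potentials, localization is known in dimension one \cite{CKM}, and near the edge of the spectrum in higher dimensions \cite{BK,DS,LZ,LLZ}. For uniformly distributed potentials, the recent preprints \cite{O1,O2} report absolutely continuous spectrum at weak disorder for $d\ge3$ and pure point spectrum for $d=2$. Building on \cite{O1}, Gao \cite{G} proposes a proof of diffusion for $d=3$, for weak uniform disorder and in an energy interval near the band edge. The work of Erd\H os, Salmhofer and Yau \cite{ESY} concerns a limit in which the disorder tends to zero. On wide strips, the bounds on Lyapunov exponents in \cite{B,BGV} assume a density and deteriorate with the width. We know of no published improvement of \eqref{ballistic} for the whole wave packet in the Bernoulli-Anderson model with $d\ge2$. The geometry matters here: on trees, weak disorder leaves the motion ballistic \cite{AW}.

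Several of our tools are classical. The martingale goes back to Furstenberg \cite{F}, and the use of analyticity in the energy to exclude reflectionless random potentials goes back to Kotani \cite{K}. The factorization is due to Wiener and Masani \cite{WM}, and the variance bound rests on the decomposition used by Efron and Stein \cite{ES}.

\section{The main result}\label{s2}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following holds for every operator \eqref{model}, in every dimension $d\ge1$. For each $p>0$ there is $C_p<\infty$, depending also on the model, with
$$
\E\,m(t,p)\le C_p\,t^p\exp\big(-c\min\{p,1\}\sqrt{\log t}\,\big),\qquad t\ge1 .
$$
Moreover, almost surely, for every $p>0$ and all sufficiently large $T$,
$$
M(T,p)\le T^p\exp\big(-c\min\{p,1\}\sqrt{\log T}\,\big).
$$
\end{theorem}

Let $v=i[H,X_1]$. The conductivity measure at infinite temperature is the positive measure $\Sigma$ with $\E\langle\delta_0,e^{itH}ve^{-itH}v\,\delta_0\rangle=\int e^{it\xi}d\Sigma(\xi)$. Its mass at zero is the Drude weight.

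\begin{coro}
For $0<\xi\le1$ we have $\Sigma([-\xi,\xi])\le C\exp(-c\sqrt{\log(1/\xi)})$.
\end{coro}

\begin{proof}
We have $\E\|X_1e^{-itH}\delta_0\|^2=\int4\xi^{-2}\sin^2(t\xi/2)\,d\Sigma(\xi)\ge\frac12t^2\,\Sigma([-1/t,1/t])$.
\end{proof}

Theorem~\ref{main} comes from a statement about strips which needs no stationarity. Fix $\Lambda,\kappa>0$. An \emph{admissible strip} of width $K$ is an operator
$$
(H\psi)_a=-\psi_{a+1}-\psi_{a-1}+V_a\psi_a,\qquad V_a=A_a+\operatorname{diag}(\omega_{(a,1)},\dots,\omega_{(a,K)}),
$$
on $\ell^2(\Z;\C^K)$ with the following properties. The $A_a$ are non-random real symmetric matrices with $\|A_a\|\le\Lambda$. The real random variables $\omega_x$ are independent, with $|\omega_x|\le\Lambda$ and $\operatorname{Var}\omega_x\ge\kappa$.

Write $P_a$ for the projection onto layer $a$ and $H_I$ for the restriction of $H$ to an interval $I\subset\Z$. For an operator $G$, write $G(a,b)$ for its $K\times K$ blocks. The transmission matrix of $I=[c,b]$, $c<b$, is
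$$
\tau_I(z)=(H_I-iP_c-iP_b-z)^{-1}(c,b).
$$
The terms $-iP_c$ and $-iP_b$ model ideal leads, and $4\hs{\tau_I(E)}^2$ is the Landauer conductance. Here $\hs{\cdot}$ is the Hilbert-Schmidt norm. For a random function $f$ of the energy we put
$$
\av{f}=\frac1K\,\E\int_\R f(E)\,\frac{dE}{\pi(1+E^2)} .
$$

\begin{theorem}\label{slab}
There are an absolute constant $c>0$ and a constant $C=C(\Lambda,\kappa)$ such that, for every admissible strip of any width and every finite interval $I$ with $|I|\ge2$,
$$
\av{\hs{\tau_I(E)}^2}\le C\exp\big(-c\sqrt{\log|I|}\,\big).
$$
\end{theorem}

We prove both theorems at the end of this section, after some preparation.

Let $n(A,y)$ be the number of singular values of $A$ that exceed $y$. We will use the standard inequalities \cite{Bh}
\begin{gather*}
n(A+B,y+y')\le n(A,y)+n(B,y'),\qquad n(AB,yy')\le n(A,y)+n(B,y'),\\
n(A,y)\le y^{-2}\hs{A}^2
\end{gather*}
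without comment. Set $\NN_I(y)=\av{n(\tau_I(E),y)}$. Throughout, $\delta>0$ is sufficiently small in terms of $\Lambda$ and $\kappa$, and
\begin{equation}\label{param}
\vartheta=\delta^{1000},\qquad s=\vartheta^{1000}.
\end{equation}
Constants $C$ depend at most on $\Lambda$ and $\kappa$. For integers $L\ge2$ define
$$
\nu(L)=\sup\NN_I(\vartheta)\le1,
$$
where the supremum is over all admissible strips of all widths and all finite $I$ with $|I|\ge L$. The following estimate is the core of the paper. It is proved in Section~\ref{s4}.

\begin{prop}\label{contraction}
If $L\ge2$ and $L'\ge s^{-6}L$, then $\nu(L')\le0.995\,\nu(L)+C\delta$.
\end{prop}

By a \emph{resolvent on} an interval $J\subset\Z$ we mean $G=(H_J-iW-z)^{-1}$, where $W$ is the projection onto some (possibly none) of the end layers of $J$. We write $z=E+i\eta$. Then $G^\top=G$ and
\begin{equation}\label{ward}
\Im G=G^*(W+\eta)G=G(W+\eta)G^* .
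\end{equation}
In particular, $\|G(a,b)\|\le1$ if $a$ and $b$ both carry a lead. If $J$ is finite and $W\ne0$, then $H_J-iW$ has no real eigenvalue, because an eigenfunction would vanish on an end layer and hence everywhere. In this case $G$ is rational and bounded on $\{\eta\ge0\}$. By compactness, the bound is uniform in $\omega$ for a given strip and a given $J$. We allow $\eta=0$ only for finite $J$, and we disregard real poles.

Split $J$ between the layers $a$ and $a+1$. Let $G_-$ and $G_+$ be the resolvents on the two parts, with the leads they inherit from $J$. For $j,j'\le a<k$, the resolvent identity gives
\begin{equation}\label{split}
\begin{split}
G(j,k)&=G_-(j,a)\,G(a+1,k)=G(j,a)\,G_+(a+1,k),\\
G(j,j')&=G_-(j,j')+G_-(j,a)\,G(a+1,a+1)\,G_-(a,j').
\end{split}
\end{equation}

Call an analytic $k\times k$ matrix function $\Gamma$ on the upper half-plane \emph{normalized} if $\Im\Gamma\ge0$ and $\|\Gamma(z)\|\le1/\Im z$. Compressions of resolvents are normalized, and so are their conditional expectations. The next lemma is proved in the appendix.

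\begin{lemma}\label{tails}
If $\Gamma$ is normalized, then for all $\eta\ge0$ and $y>0$,
$$
\int_\R\tr\Im\Gamma(E+i\eta)\,dE\le\pi k,\qquad\int_\R n(\Gamma(E+i\eta),y)\,dE\le\frac{4\pi k}{y}.
$$
\end{lemma}

It implies that the number of open channels hardly depends on the boundary conditions.

\begin{lemma}\label{bc}
Let $G$ be a resolvent on $J$ and let $I=[c,b]\subset J$, $c<b$.

{\rm(a)} We have $G(c,b)=Y_1\tau_I(z)Y_2$ and $\tau_I(z)=Y_3G(c,b)Y_4$, with matrices that satisfy $\av{n(Y_j,3\delta^{-2})}\le8\delta$ for each fixed $\eta$.

{\rm(b)} If $\eta|I|\le\delta y^2$, then
$$
\av{n(G(c,b),\delta^{-5}y)}\le\NN_I(y)+C\delta,\qquad\NN_I(\delta^{-5}y)\le\av{n(G(c,b),y)}+C\delta .
$$
\end{lemma}

\begin{proof}
The compression of $G$ to $I$ is $(H_I-Z_cP_c-Z_bP_b-z)^{-1}$. Each of $Z_c,Z_b$ is $0$, or $i$, or a diagonal block of the resolvent on the adjacent part of $J\setminus I$. Change these two matrices to $i$, one at a time. If $G$ and $G'$ differ only in that $Z_c$ is replaced by $Z_c'$, then
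$$
G(c,b)=\big(1+G(c,c)(Z_c-Z_c')\big)G'(c,b).
$$
There is a similar formula at $b$, with the factor on the right. All the diagonal blocks that occur are normalized, so Lemma~\ref{tails} gives (a).

Now let $G_I$ be the resolvent on $I$ with two leads. Then
$$
\tau_I(z)-\tau_I(E)=i\eta P_cG_I(z)G_I(E)P_b .
$$
By \eqref{ward}, $\|P_cG_I(z)\|^2\le1/\eta$ and $\hs{G_I(E)P_b}^2\le\tr\Im G_I(E)$. Hence
$$
\av{\hs{\tau_I(z)-\tau_I(E)}^2}\le\eta|I|,
$$
and so $\av{n(\tau_I(z)-\tau_I(E),y)}\le\delta$. Together with (a), this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slab}]
Iterating Proposition~\ref{contraction} gives $\nu(2\lceil s^{-6}\rceil^k)\le0.995^k+C\delta$. For large $T$, take $\delta=e^{-\sqrt{\log T}}$ and let $k$ be the integer part of $10^{-8}\sqrt{\log T}$. We obtain, with an absolute $c\in(0,1)$,
\begin{equation}\label{nubound}
\nu(L)\le Ce^{-c\sqrt{\log T}}\qquad\text{for all }L\ge\sqrt T .
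\end{equation}
Since $\|\tau_I\|\le1$, we have $\av{\hs{\tau_I}^2}\le\nu(|I|)+\vartheta^2$. Now take $T=|I|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Restrict $H$ to $\Z\times[1,R]^{d-1}$ and call the result $H_R$. Given $U$, this is an admissible strip of width $K=R^{d-1}$, with $\Lambda$ and $\kappa$ independent of $R$. Let $T$ be large, and put $\eta=1/T$, $\delta=e^{-\sqrt{\log T}}$ and $L=\lfloor\vartheta^3T\rfloor\ge\sqrt T$. With $G=(H_R-z)^{-1}$, consider the contraction
$$
\mathcal A=\eta\,P_{\le0}\,G\,P_{>L}.
$$
Let $R_-$ and $R_+$ be the diagonal blocks, at the layers $0$ and $L+1$, of the resolvents on $(-\infty,0]$ and $[L+1,\infty)$. By \eqref{split} and \eqref{ward}, $\mathcal A$ has the same non-zero singular values as
$$
(\Im R_-)^{1/2}\,G(1,L)\,(\Im R_+)^{1/2}.
$$
In particular its rank is at most $K$. Lemmas~\ref{tails} and~\ref{bc}(b) give $\av{n(\mathcal A,\delta^{-7}\vartheta)}\le\nu(L)+C\delta$. Hence $\av{\hs{\mathcal A}^2}\le\nu(L)+C\delta$. For $|E|\ge2\Lambda+3$ we also have $\hs{\mathcal A}^2\le CK\eta^2E^{-2}$. By \eqref{nubound},
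$$
\frac1K\,\E\int_\R\hs{\mathcal A}^2\,dE\le Ce^{-c\sqrt{\log T}} .
$$
By stationarity in the first coordinate and Plancherel's theorem, the left side equals
$$
\frac\pi T\cdot\frac1K\sum_{x:\,x_1=0}\ \frac2T\int_0^\infty e^{-2t/T}\sum_y(y_1-L)_+\,\E\big|e^{-itH_R}(y,x)\big|^2\,dt .
$$
Let $R\to\infty$. The power series of the exponential shows that the kernel approaches that of $H$ when $x$ is far from the boundary. By Fatou's lemma, the Abelian mean of the expectation of $(X_1-L)_+$ in the state $e^{-itH}\delta_0$ is at most $CTe^{-c\sqrt{\log T}}$. The same argument applies to each $\pm X_j$. Thus
\begin{equation}\label{first}
\E\,M(T,1)\le CTe^{-c\sqrt{\log T}} .
\end{equation}
From here on, $c$ may decrease by absolute factors.

We have $M(T,1)\le2M(2^k,1)$ for $2^{k-1}\le T\le2^k$. So \eqref{first}, Markov's inequality and the Borel-Cantelli lemma give the almost sure statement for $p=1$. For other $p$, use \eqref{ballistic} together with $M(T,p)\le M(T,1)^p$ if $p\le1$, and with $M(T,p)^2\le M(T,1)M(T,2p-1)$ if $p\ge1$. The last inequality also gives $\E\,M(T,2)\le CT^2e^{-c\sqrt{\log T}}$.

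It remains to remove the time average. For bounded covariant random operators $B$, set $|\!|\!|B|\!|\!|^2=\E\|B\delta_0\|^2$. By stationarity, $|\!|\!|B^*|\!|\!|=|\!|\!|B|\!|\!|$. Hence this norm is unchanged when $B$ is multiplied on either side by $e^{-itH}$. Since $\E\,m(t,2)=\sum_j|\!|\!|[X_j,e^{-itH}]|\!|\!|^2$, the Leibniz rule shows that $(\E\,m(t,2))^{1/2}$ is subadditive in $t$. Therefore
$$
\E\,m(t,2)\le\frac4t\int_0^t\E\,m(u,2)\,du\le2e^2\,\E\,M(t,2).
$$
This is \eqref{headline}. The remaining values of $p$ follow from H\"older's inequality and \eqref{ballistic}.
\end{proof}

\section{Disordered slabs: Comparison of lengths}\label{s3}

We need two comparisons. A long slab has essentially no more open channels than any of its parts. Also, the threshold at which a channel counts as open can be lowered drastically by making the slab longer. Let $N=10^6$.

\begin{lemma}\label{compare}
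{\rm(a)} If $I'\subset I$ and $|I'|\ge2$, then $\NN_I(y)\le\NN_{I'}(\delta^6y)+C\delta$.

{\rm(b)} If $L\ge2$ and $|I|\ge NL$, then $\NN_I(s^2)\le1.008\,\nu(L)+C\delta$.
\end{lemma}

\begin{proof}
(a) Let $I=[c,b]$ and $I'=[c',b']$, and let $G$ be the resolvent on $I$ with two leads, at real energy. By \eqref{split}, $\tau_I=\tau_-G(c',b')\tau_+$. Here $\tau_-=G_-(c,c'-1)$ if $c'>c$, and $\tau_-=1$ otherwise; $\tau_+$ is defined similarly. In the first case, \eqref{ward} gives $\tau_-^*\tau_-=\Im G_-(c'-1,c'-1)$. Thus $\av{n(\tau_\pm,\delta^{-1/2})}\le\delta$ by Lemma~\ref{tails}. Now apply Lemma~\ref{bc}(b).

(b) Cut $I$ into $N$ consecutive intervals $I_k$ of length at least $L$. Repeated use of \eqref{split} writes $\tau_I$ as a product of $N$ blocks. The $k$-th block joins the two ends of $I_k$ and belongs to a resolvent on $I_k\cup\dots\cup I_N$. By Lemma~\ref{bc}(a),
$$
\tau_I=\prod_{k=1}^NY_k\tau_{I_k}Y_k' .
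$$
Replace the singular values of $Y_k$ and $Y_k'$ that exceed $3\delta^{-2}$ by zero, and call the new product $\widehat\tau$. Then $\av{\operatorname{rank}(\tau_I-\widehat\tau)}\le16N\delta$.

Let $j=n(\widehat\tau,s^2)$ and $n_k=n(\tau_{I_k},\vartheta)$. The product of the $j$ largest singular values is submultiplicative, and $\|\tau_{I_k}\|\le1$. Hence
$$
\vartheta^{2000j}=s^{2j}\le\delta^{-5Nj}\prod_k\vartheta^{\,j-n_k}=\vartheta^{\,0.995Nj-\sum_kn_k}.
$$
This means that $0.993\,j\le N^{-1}\sum_kn_k$. Averaging proves (b).
\end{proof}

\section{Disordered slabs: The contraction estimate}\label{s4}

In this section we prove Proposition~\ref{contraction}. Fix an admissible strip and an interval $I=[c,b]$ with $|I|\ge s^{-6}L$. Put
$$
\nu_0=\nu(L),\qquad\nu_1=\NN_I(\vartheta).
$$
We must show that $\nu_1\le0.995\,\nu_0+C\delta$. From now on $G$ is the resolvent on $I$ with two leads, and
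\begin{equation}\label{scales}
\eta=\frac{s^3}{NL},\qquad\ell_0=\Big\lfloor\frac{\vartheta^5}{\eta}\Big\rfloor,\qquad\ell=\Big\lceil\frac1{s\eta}\Big\rceil .
\end{equation}
Functions will be evaluated either at real $E$ or at $z=E+i\eta$. By Lemma~\ref{compare}(a) and Lemma~\ref{bc}(b), every resolvent $G'$ on a subinterval of $I$ satisfies
\begin{equation}\label{open}
\av{n(G'(j,k),\vartheta^2)}\ge\nu_1-C\delta\qquad(j<k).
\end{equation}
This holds at real energies for all $j<k$ in the subinterval, and at $z$ provided that $k-j<2\ell_0$.

We will also use that the Poisson extension $f(z)$ of a non-negative random function $f(E)$ satisfies
\begin{equation}\label{poisson}
(1+\eta)^{-1}\av{f(E)}\le\av{f(z)}\le(1+\eta)\av{f(E)} .
\end{equation}
Indeed, the ratio of the Cauchy densities of widths $1+\eta$ and $1$ lies between these two constants.

Let $\F_a$ be the $\sigma$-algebra generated by the layers up to $a$. For a cut between $a$ and $a+1$, let $G_-$ be the resolvent on $[c,a]$ with its lead at $c$. Set
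\begin{gather*}
\tau=G_-(c,a),\qquad R=G_-(a,a),\qquad\Xi=\Im R(z),\\
B=\E[G(a+1,a+1)\,|\,\F_{a+\ell}]-\E[G(a+1,a+1)\,|\,\F_a].
\end{gather*}
At real energies, $\tau^*\tau=\Im R$ by \eqref{ward}.

\begin{lemma}\label{cut}
There is $a$ with $c+\ell\le a<b-\ell$ such that $\av{\hs{\tau B\tau^\top(E)}^2}\le s$.
\end{lemma}

\begin{proof}
By \eqref{split},
$$
\tau B\tau^\top=\E[G(c,c)\,|\,\F_{a+\ell}]-\E[G(c,c)\,|\,\F_a].
$$
For $a=c+j\ell$ with $1\le j\le\lceil1/s\rceil$, these are orthogonal martingale differences. All these $a$ lie in the stated range, since $|I|\ge s^{-6}L$. The claim follows from $\av{\hs{G(c,c)}^2}\le1$.
\end{proof}

We fix this $a$. The rational function $\tau^*\tau+s^2$ is positive definite on $\R\cup\{\infty\}$. By the spectral factorization theorem \cite{WM,Y}, there is a rational matrix function $O$ such that $O$ and $O^{-1}$ are bounded on the closed upper half-plane and
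$$
O(E)^*O(E)=\tau(E)^*\tau(E)+s^2,\qquad E\in\R .
$$
It is unique up to a constant unitary factor on the left. So $Q=O(z)^*O(z)$ is determined by the layers up to $a$; it is a Borel function of them by Szeg\H o's extremal characterization. We have
\begin{equation}\label{Q}
s^2\le Q\le\Xi+s^2 .
\end{equation}
The first inequality is the maximum principle for $O^{-1}$. The second holds because $\|Ov\|^2$ is subharmonic for each vector $v$, while $\Im R$ is harmonic. Define
$$
F=(Q-s^2)^{1/2},\qquad\Theta=F\,G(a+1,a+1;z)\,F^\top,\qquad\Psi=F\,P_{a+1}G(z).
$$
Here $\Psi$ has $K$ rows, and one column $\psi_x$ for each site $x$ of the slab.

Write $g=G(a+1,a+1;z)$. The Schur complement formula gives $\Im g\ge g^*\Xi g$. Thus $g_1=\Xi^{1/2}g\,\Xi^{1/2}$ satisfies $\Im g_1\ge g_1^*g_1$, and so $\|g_1\|\le1$. The matrix $\Xi$ is real, and $F^2\le\Xi$ by \eqref{Q}. Together with \eqref{ward}, this yields
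\begin{equation}\label{bounded}
\|\Theta\|\le1,\qquad\eta\,\Psi\Psi^*\le F\,(\Im g)\,F\le1 .
\end{equation}

We will estimate the quantity
$$
\mathcal V=\av{\hs{\Theta-\E[\Theta\,|\,\F_a]}^2}
$$
from above and from below.

\begin{lemma}\label{upper}
$\mathcal V\le Cs^{2/3}$.
\end{lemma}

\begin{proof}
Let $\Phi(A)=\log\det(1+A^*A)=\int_0^\infty n(A,y)\frac{2y\,dy}{1+y^2}$, and let $Z=OBO^\top$. The function $Z$ is analytic and bounded in the closed upper half-plane. By the Cauchy-Binet formula, $\det(1+Z^*Z)$ is a sum of squared moduli of analytic functions. Hence $\Phi(Z)$ is subharmonic, and \eqref{poisson} gives
\begin{equation}\label{subh}
\av{\Phi(Z(z))}\le2\av{\Phi(Z(E))}.
\end{equation}

At real energies, $\binom{\tau}{s}O^{-1}$ is an isometry. So $Z$ has the same non-zero singular values as
$$
\begin{pmatrix}\tau B\tau^\top&s\,\tau B\\ s\,B\tau^\top&s^2B\end{pmatrix}.
$$
Since $B^\top=B$, it follows that
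$$
n(Z,y)\le n(\tau B\tau^\top,y/4)+2n(s\tau B,y/4)+n(s^2B,y/4).
$$
The matrix $B$ is a difference of two normalized functions. Lemma~\ref{tails} therefore gives $\av{n(B,y)}\le16/y$, and it also gives $\av{n(\tau,y)}\le y^{-2}$. Consequently
$$
\av{n(\tau B,y)}\le\av{n(\tau,y^{1/3})}+\av{n(B,y^{2/3})}\le17y^{-2/3}.
$$
Integrating over $y$ and using Lemma~\ref{cut}, we get $\av{\Phi(Z(E))}\le Cs^{2/3}$.

Since $F^2\le Q$, the singular values of $FB(z)F^\top$ are bounded by those of $Z(z)$. They are also at most $2$, because
$$
FB(z)F^\top=\E[\Theta\,|\,\F_{a+\ell}]-\E[\Theta\,|\,\F_a].
$$
Thus $\hs{FB(z)F^\top}^2\le C\Phi(Z(z))$, and \eqref{subh} gives $\av{\hs{FB(z)F^\top}^2}\le Cs^{2/3}$.

It remains to compare $\Theta$ with $\E[\Theta\,|\,\F_{a+\ell}]$. Let $\widetilde\omega$ agree with $\omega$ on all layers up to $a+\ell$, and mark the corresponding objects with a tilde. Let $\chi$ be the function of the layer that equals $1$ up to $a+1$, equals $0$ from $a+\ell+1$ on, and is linear in between. Then $\chi\widetilde H=\chi H$, so $G\chi-\chi\widetilde G=G[\chi,H_I]\widetilde G$. Hence $\Theta-\widetilde\Theta=\Psi[\chi,H_I]\widetilde\Psi^\top$. By \eqref{bounded}, this has norm at most $2/(\eta\ell)\le2s$. Therefore $\|\Theta-\E[\Theta\,|\,\F_{a+\ell}]\|\le2s$, and the lemma follows.
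\end{proof}

The upper bound is useful only if the filter $F$ does not annihilate the open channels. The loss in the factorization is measured by
$$
\mathcal D=\log\det(\Xi+s^2)-\log\det Q\ge0 .
$$
We now show that this loss is small unless many channels close between the two scales.

\begin{lemma}\label{defect}
$\av{\mathcal D}\le(2.02\,\nu_0-1.99\,\nu_1+C\delta)\log(1/s)$.
\end{lemma}

\begin{proof}
The function $\log|\det(O/s)|^2$ is bounded and harmonic, with boundary values $\log\det(1+s^{-2}\tau^*\tau)$. Each singular value of $\tau$ above $\vartheta^2$ contributes at least $1.996\log(1/s)$ to the latter. By \eqref{poisson} and \eqref{open},
\begin{equation}\label{d1}
\av{\log\det(s^{-2}Q)}\ge(1.99\,\nu_1-C\delta)\log(1/s).
\end{equation}

Next we count the eigenvalues of $\Xi$. Let $I'=[c',a]$ have length $NL$, and let $R'$ be the diagonal block at $c'-1$ of the resolvent on $[c,c'-1]$ with its lead at $c$. By \eqref{ward} and \eqref{split}, at the energy $z$,
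\begin{equation}\label{nearfar}
\Xi=\eta\,A^*A+G_-(c',a)^*(\Im R')\,G_-(c',a),\qquad A=P_{I'}G_-P_a .
\end{equation}

For the first term, let $G_0$ be the resolvent on $[c,a]$ with two leads, and let $A_0=P_{I'}G_0P_a$. The resolvent identity gives $A=A_0(1-iR)$. Moreover, $\hs{A_0}^2\le\tr P_{I'}\Im G_0$, so $\av{\eta\hs{A_0}^2}\le\eta NL=s^3$. Since $\av{n(1-iR,2/\delta)}\le4\delta$, we find
$$
\av{n(\eta A^*A,\delta s^2/2)}\le4\delta+8s\delta^{-3}\le C\delta .
$$

For the second term, note that $\av{n(\Im R',1/\delta)}\le\delta$. Lemma~\ref{bc}(b) with $y=\delta^7s$, followed by Lemma~\ref{compare}(b), gives
$$
\av{n(G_-(c',a),\delta s/2)}\le\NN_{I'}(s^2)+C\delta\le1.008\,\nu_0+C\delta .
$$
Altogether, $\av{n(\Xi,\delta s^2)}\le1.008\,\nu_0+C\delta$.

An eigenvalue $\xi$ of $\Xi$ contributes $\log(1+\xi/s^2)$ to $\log\det(1+s^{-2}\Xi)$. This is at most $\delta$ if $\xi\le\delta s^2$. In all cases it is at most $\log(2\delta^{-1}s^{-2})+\delta\xi\le2.001\log(1/s)+\delta\xi$. Since $\av{\tr\Xi}\le1$, we conclude that
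$$
\av{\log\det(1+s^{-2}\Xi)}\le(2.02\,\nu_0+C\delta)\log(1/s).
$$
Subtracting \eqref{d1} completes the proof.
\end{proof}

Let $\mathcal Z$ be the set of the $K\ell_0$ sites in the layers $a+1,\dots,a+\ell_0$, and let $\gamma_x=G(x,x;z)$ be the diagonal entry at the site $x$. Call $x\in\mathcal Z$ \emph{active} if
$$
\|\psi_x\|>\vartheta^{31}\qquad\text{and}\qquad|\gamma_x|\le1/\delta .
$$
Put $\rho=\ell_0^{-1}\av{\#\{x\in\mathcal Z:x\text{ is active}\}}$.

\begin{lemma}\label{active}
$\rho\ge\nu_1-20\av{\mathcal D}/\log(1/s)-C\delta$.
\end{lemma}

\begin{proof}
By \eqref{Q}, the positive matrix $(\Xi+s^2)^{-1/2}Q(\Xi+s^2)^{-1/2}$ is a contraction, and its determinant is $e^{-\mathcal D}$. So at most $20\mathcal D/\log(1/s)$ of its eigenvalues lie below $s^{1/20}=\vartheta^{50}$. On a subspace of at most this codimension we therefore have
\begin{equation}\label{a1}
\|Fv\|^2\ge\vartheta^{50}\,v^*\Xi v-s^2\|v\|^2 .
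\end{equation}

Fix a layer $k\in[a+1,a+\ell_0]$ and put $Y=G(a+1,k;z)$. For $a-\ell_0<j\le a$, let $\Pi_j$ be the spectral projection of $G(j,k)^*G(j,k)$ onto $(\vartheta^4,\infty)$. Let $\Pi$ be the average of these $\ell_0$ projections. By \eqref{ward} and \eqref{split},
$$
Y^*\Xi Y\ge\eta\sum_{a-\ell_0<j\le a}G(j,k)^*G(j,k)\ge\eta\ell_0\vartheta^4\,\Pi\ge\tfrac12\vartheta^9\,\Pi .
$$
Since $0\le\Pi\le1$, the spectral subspace on which $\Pi>\delta$ has dimension at least $\tr\Pi-\delta K$. By \eqref{open}, $\av{\tr\Pi}\ge\nu_1-C\delta$.

Intersect this subspace with the preimage under $Y$ of the subspace in \eqref{a1}, and with the spectral subspace on which $Y^*Y\le\delta^{-2}$. The last one has codimension $n(Y,1/\delta)$. Lemma~\ref{tails}, applied to the compression of $G$ to the layers $a+1$ and $k$, gives $\av{n(Y,1/\delta)}\le8\delta$. For unit vectors $w$ in the intersection,
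$$
\|FYw\|^2\ge\tfrac12\delta\vartheta^{59}-s^2\delta^{-2}>\vartheta^{60}.
$$
Hence
\begin{equation}\label{a2}
\av{n(FY,\vartheta^{30})}\ge\nu_1-20\av{\mathcal D}/\log(1/s)-C\delta .
\end{equation}

The columns of $FY$ are the vectors $\psi_x$ with $x$ in layer $k$. Those of norm at most $\vartheta^{31}$ form a matrix with at most $\vartheta^2K$ singular values above $\vartheta^{30}$. So the number of the other columns is at least $n(FY,\vartheta^{30})-\vartheta^2K$. By Lemma~\ref{tails}, the number of $x$ in layer $k$ with $|\gamma_x|>1/\delta$ has $\av{\,\cdot\,}$-average at most $4\delta$. Now use \eqref{a2} and average over $k$.
\end{proof}

The next lemma is the only place where we use that every site is random.

\begin{lemma}\label{lower}
If $\rho\ge\delta$, then $\mathcal V\ge\frac14\vartheta^{387}$.
\end{lemma}

\begin{proof}
For $x\in\mathcal Z$, let $\omega^x$ be obtained from $\omega$ by replacing $\omega_x$ with an independent copy $\omega_x'$. Put $\lambda=\omega_x'-\omega_x$. The matrix $F$ is not affected by this change. The rank one formula gives
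$$
D_x:=\Theta(\omega)-\Theta(\omega^x)=\lambda\,\psi_x(\omega)\psi_x(\omega^x)^\top=\frac{\lambda}{1+\lambda\gamma_x}\,\psi_x\psi_x^\top .
$$
As $D_x$ has rank at most one, \eqref{bounded} implies $\hs{D_x}\le2$. Given $\omega$, the mean of $\lambda^2$ is at least $\kappa$. So at an active site the conditional mean of $\hs{D_x}^2$ is at least $\kappa\vartheta^{124}(1+2\Lambda/\delta)^{-2}$. Since $\rho\ge\delta$ and $\delta$ is small,
\begin{equation}\label{influence}
\sum_{x\in\mathcal Z}\av{\hs{D_x}^2}\ge\ell_0\vartheta^{125}.
\end{equation}

Fix the energy. For $S\subset\mathcal Z$, let $\E_S$ denote integration over $(\omega_y)_{y\in S}$. The matrices $\E_{S\setminus\{x\}}\Theta-\E_S\Theta$, $x\in S$, are mutually orthogonal projections of $\Theta-\E[\Theta\,|\,\F_a]$ in $L^2$. By Bessel's inequality,
\begin{equation}\label{bessel}
\begin{split}
\E\hs{\Theta-\E[\Theta\,|\,\F_a]}^2&\ge\frac12\sum_{x\in S}\E\hs{\E_{S\setminus\{x\}}D_x}^2\\
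&=\frac12\sum_{x\in S}\Big(\E\hs{D_x}^2-\frac12\E\hs{D_x-\widetilde D_x}^2\Big).
\end{split}
\end{equation}
Here the tilde means that the variables in $S\setminus\{x\}$ have been resampled. We now choose $S$ at random, including each site of $\mathcal Z$ independently with probability $\epsilon=\vartheta^{262}/\ell_0$. The event $x\in S$ is independent of $S\setminus\{x\}$. After averaging over $S$, the sum in \eqref{bessel} thus becomes $\epsilon$ times the sum over all of $\mathcal Z$.

Let $\omega^S$ be obtained by resampling all of $S$. The matrix $\Psi(\omega)-\Psi(\omega^S)$ has rank at most $|S|$. By \eqref{bounded}, its norm is at most $2\eta^{-1/2}$. Since $x\notin S$ with probability at least $1/2$, we get
\begin{equation}\label{stable}
\sum_{x\in\mathcal Z}\E\|\psi_x-\widetilde\psi_x\|^2\le2\,\E\hs{\Psi(\omega)-\Psi(\omega^S)}^2\le\frac{8\epsilon K\ell_0}{\eta}.
\end{equation}
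The bound \eqref{bounded} also gives $\sum_x\mathbb P(\|\psi_x\|>y)\le K/(\eta y^2)$.

Four vectors enter $D_x$ and $\widetilde D_x$, and each has the same law as $\psi_x$. If all four have norm at most $y$, then
$$
\hs{D_x-\widetilde D_x}\le2\Lambda y\big(\|\psi_x(\omega)-\widetilde\psi_x(\omega)\|+\|\psi_x(\omega^x)-\widetilde\psi_x(\omega^x)\|\big),
$$
and the two differences on the right have the same law. Otherwise we use $\hs{D_x-\widetilde D_x}\le4$. Take $y^2=(\epsilon\ell_0)^{-1/2}=\vartheta^{-131}$. Using \eqref{stable} and $\eta^{-1}\le2\ell_0\vartheta^{-5}$, we obtain
$$
\frac1K\sum_{x\in\mathcal Z}\E\hs{D_x-\widetilde D_x}^2\le\frac C\eta\big(y^{-2}+y^2\epsilon\ell_0\big)\le C\ell_0\vartheta^{126}.
$$
This holds at every energy. Inserting it and \eqref{influence} into \eqref{bessel} gives
$$
\mathcal V\ge\tfrac12\epsilon\ell_0\big(\vartheta^{125}-C\vartheta^{126}\big)\ge\tfrac14\vartheta^{387}.
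$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{contraction}]
We have $s^{2/3}\le\vartheta^{666}$. So for small $\delta$, Lemmas~\ref{upper} and~\ref{lower} force $\rho<\delta$. By Lemmas~\ref{active} and~\ref{defect},
$$
\nu_1\le20\,(2.02\,\nu_0-1.99\,\nu_1)+C\delta .
$$
That is, $40.8\,\nu_1\le40.4\,\nu_0+C\delta$. Taking the supremum over strips and intervals finishes the proof.
\end{proof}

\section{Further remarks}

\subsection{Backgrounds and other graphs}
The constants in Theorem~\ref{slab} depend on the background only through $\Lambda$. Thus no bounded background potential can compensate for the disorder. The matrices $A_a$ are arbitrary, so the theorem also applies to $\Z\times\mathcal G$ for every finite graph $\mathcal G$, with constants that depend on $\mathcal G$ only through its maximal degree. That the $A_a$ are real is used in the symmetry $G^\top=G$, which expresses time reversal invariance. In Theorem~\ref{main}, $U$ may for instance be periodic or quasi-periodic with a random phase, or a random dimer potential. By the triangle inequality and stationarity, $\delta_0$ may be replaced by any finitely supported initial state.

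\subsection{Open problems}
Theorem~\ref{main} does not show that the transport exponent is smaller than the ballistic one. Does $\E\,m(t,2)\le Ct^{2-c}$ hold for the Bernoulli-Anderson model in all dimensions? The source of our rate is visible in Proposition~\ref{contraction}. When the fraction of open channels is about $\delta$, we can only bound the backscattering from below by a power of $\delta$. We must then multiply the length by a power of $1/\delta$ to close a fixed fraction of those channels. A power law would follow if a bounded factor were enough.

Our theorem also does not cover the continuum models of \cite{DLS} or their analogues on $\R^d$. There a single random variable acts as a perturbation of higher rank. The backscattering $D_x$ can then vanish on an open channel, as it does at a critical energy. To extend the method, one would have to show that \eqref{influence} fails only on a polynomially small set of energies.

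\appendix

\section{Singular values of Herglotz matrices}

Weak type bounds such as Lemma~\ref{tails} are well known; the scalar case goes back to Boole and Loomis, and operator versions are in \cite{N}. We give a short proof with constants that are linear in the dimension.

\begin{proof}[Proof of Lemma~\ref{tails}]
The function $\tr\Gamma$ is the Borel transform of a positive measure of mass at most $k$. This gives the first bound for $\eta>0$, and Fatou's lemma gives it for $\eta=0$.

For the second bound, note that $1-i\Gamma/y$ has real part at least $1$. So $S=(1-i\Gamma/y)^{-1}$ is a contraction. The function $\Gamma_y=\Gamma S$ satisfies
$$
\Im\Gamma_y=S^*\big(\Im\Gamma+y^{-1}\Gamma^*\Gamma\big)S\ge y^{-1}\Gamma_y^*\Gamma_y .
$$
In particular it is normalized, and the first bound yields $\int\hs{\Gamma_y}^2\,dE\le\pi ky$. If $\|\Gamma v\|>y\|v\|$, then $w=S^{-1}v$ satisfies $\Gamma_yw=\Gamma v$ and $\|w\|<2\|\Gamma v\|/y$. Hence
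$$
n(\Gamma,y)\le n(\Gamma_y,y/2)\le4y^{-2}\hs{\Gamma_y}^2 ,
$$
and the claim follows by integration.
\end{proof}

\end{document}
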